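\documentclass[oneside,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\sr}{sr}
\DeclareMathOperator{\trdeg}{tr.deg}
\DeclareMathOperator{\diag}{diag}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Aff}{\mathbb A}
\newcommand{\ee}{\mathbf e}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{prob}[lem]{Problem}
\numberwithin{equation}{section}

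\begin{document}

\title{Projective modules over group rings of nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{19A13, 16S34, 19B10, 16D40, 57K20}
\keywords{nilpotent group, integral group ring, projective module, Serre's problem,
unimodular row, stable rank}

\begin{abstract}
Let $K$ be a commutative Noetherian ring of finite Krull dimension $d$. Let $\Gamma$ be a nilpotent group.
We prove that the elementary group $\E_n(K\Gamma)$ acts transitively on unimodular rows of length
$n\ge\max(3,d+2)$. In particular, if $\Gamma$ is torsion-free, then all finitely generated projective modules
of rank $\ge 2$ over the integral group ring $\ZZ\Gamma$ are free, and the same holds with any principal ideal
domain in place of $\ZZ$. We also bound the stable rank of $K\Gamma$ in terms of the first Betti number of
$\Gamma$, and classify finite $2$-complexes of Euler characteristic $\ge 2$ whose fundamental group is
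the Heisenberg group.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a principal ideal domain, for instance, $\ZZ$ or a field. Let $\Gamma$ be a finitely generated
torsion-free nilpotent group. If $\Gamma$ is abelian, then $K\Gamma$ is a ring of Laurent polynomials, and all
finitely generated projective $K\Gamma$-modules are free by the theorem of A.~A.~Suslin~\cite{Su} and
R.~G.~Swan~\cite{Sw}. If $\Gamma$ is not abelian, such modules are still stably free, but
there are non-free ones of rank $1$, by the work of V.~A.~Artamonov~\cite{Ar81}, J.~Lewin~\cite{Le} and
J.~T.~Stafford~\cite{Sf85}. Here the rank of $P$ is the rank of the $K$-module $P\otimes_{K\Gamma}K$.
This leaves the following form of Serre's problem.

\begin{prob}\label{prob:1}
Let $K$ be a principal ideal domain, and let $\Gamma$ be a torsion-free nilpotent group.
Is every finitely generated projective $K\Gamma$-module of rank $\ge 2$ free?
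\end{prob}

For a long time no non-free projective $\ZZ G$-module of rank $\ge 2$ was known for any torsion-free group $G$;
see~\cite[p.~2950]{AB} and the discussion in~\cite[\S 1.2]{Ni}. J.~Nicholson~\cite{Ni} found such modules for free
products of trefoil groups. For a nilpotent group of Hirsch length $h$, Stafford's stable range
theorem~\cite{Sf77}, \cite[Ch.~11]{MR} gives freeness in ranks $\ge h+\dim K+1$.
To our knowledge, this was the best general bound, and Problem~\ref{prob:1} was open already for the
integral group ring of the Heisenberg group, where the bound equals $5$. Freeness in all ranks $\ge 2$ was known for
some related rings: for Weyl algebras in characteristic $0$~\cite{Sf78}, for quantum polynomials with
parameters in general position~\cite{Ar94}, and for certain crossed products~\cite{Ar95}.

We answer Problem~\ref{prob:1} in the affirmative. The answer is a special case of the next theorem, which
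allows torsion in the group and coefficients of any dimension.

\begin{thm}\label{thm:main}
Let $K$ be a commutative Noetherian ring of finite Krull dimension $d$, and let $\Gamma$ be a finitely generated
nilpotent group. Set $A=K\Gamma$.
\begin{enumerate}
\item\label{item:red} There is a normal subgroup $\Delta$ of $\Gamma$ such that the centre of $\Gamma/\Delta$
has finite index, and the ideal $I=\ker\bigl(A\to K[\Gamma/\Delta]\bigr)$ has the following property.
Let $(a_1,\ldots,a_m,c)$, $m\ge 2$, be a unimodular row over $A$ such that $(a_1,\ldots,a_m)$ is unimodular
modulo $I$. Then
$$
(a_1+cx_1,\ldots,a_m+cx_m)
$$
is unimodular for some $x_1,\ldots,x_m\in I$.
\item\label{item:trans} For any $n\ge\max(3,d+2)$, the elementary group $\E_n(A)$ acts transitively on the
unimodular rows of length $n$ over $A$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:free}
Let $K$ be a principal ideal domain, and let $\Gamma$ be a locally nilpotent group. Then all finitely generated
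stably free $K\Gamma$-modules of rank $\ge 2$ are free. If $\Gamma$ is moreover torsion-free, then all finitely
generated projective $K\Gamma$-modules of rank $\ge 2$ are free.
\end{cor}

For free abelian $\Gamma$, statement~\eqref{item:trans} is due to Suslin~\cite{Su}, with the same bound on $n$.
The examples of rank $1$ show that the condition $n\ge 3$ is necessary, and the coordinate rings of real
spheres show that the condition $n\ge d+2$ is necessary already for $\Gamma=1$.

The proof of Theorem~\ref{thm:main} has two parts. The ring $A/I$ is finite over a ring of Laurent polynomials,
and we treat it by Quillen's patching~\cite{Q}, combined with the substitution used in the
``diagonal argument'' of A.~Stavrova~\cite{St}. At a prime ideal not containing $I$, we add to the row a linear
function of central parameters, chosen so that the obstruction to unimodularity is a finitely generated module
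over a localized quotient of $A$. The polynomial growth of $\Gamma$ then forces many relations between the
parameters on this module, and a sieve finds values of the parameters at which the module vanishes. The sieve is
needed because the coefficient ring may have finite residue fields.

Statement~\eqref{item:red} also lets us replace the Hirsch length by the first Betti number in
Stafford's bound $\sr(K\Gamma)\le d+h+1$ for the stable rank.

\begin{cor}\label{cor:sr}
Under the assumptions of Theorem~\ref{thm:main}, let $b$ be the rank of the abelian group
$\Gamma/[\Gamma,\Gamma]$. Then $\sr(K\Gamma)\le\max(2,d+b+1)$. In particular, $\sr(\ZZ\Gamma)\le b+2$.
\end{cor}

Our last corollary concerns the homotopy classification of $2$-complexes. For the groups below, the general
bound in terms of Krull dimension~\cite[Proposition 2.7]{Ha} gives uniqueness after adding five $2$-spheres.

\begin{cor}\label{cor:top}
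Let $\Gamma$ be a finitely generated torsion-free nilpotent group of Hirsch length $3$, e.g.\ the Heisenberg group.
Any two finite connected $2$-complexes with fundamental group $\Gamma$ and the same Euler characteristic
$\chi\ge 2$ are homotopy equivalent.
\end{cor}

\section{Preliminaries on nilpotent group rings}

All modules are right modules, and all polynomial variables are central. A row $u=(u_1,\ldots,u_n)$ over a ring $A$
is \emph{unimodular} if the right ideal $\fr=\sum u_iA$ equals $A$. For any two ideals $J$, $J'$ of $A$,
\begin{equation}\label{eq:prod}
\text{a row unimodular modulo $J$ and modulo $J'$ is unimodular modulo $JJ'$,}
\end{equation}
since $A=\fr+(\fr+J)J'\subseteq\fr+JJ'$. The group $\E_n(A)$ generated by the elementary matrices $e_{ij}(x)$
acts on unimodular rows from the right. We write $u\sim u'$ if $u$ and $u'$ lie in one orbit, and set
$\ee=(1,0,\ldots,0)$. If a proper subrow of $u$ is unimodular, then $u\sim\ee$.

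The inequality $\sr(A)\le m$ means that for any unimodular row $(a,c)$, where $a$ is a row of length $m$, there is
a row $x$ such that $a+cx$ is unimodular. This condition for $m$ implies the one for $m+1$~\cite{Va}. By the theorems of
H.~Bass~\cite[Ch.~V, \S 3]{Ba}, a semilocal ring has stable rank $1$, and a module-finite algebra over a commutative
Noetherian ring of dimension $e$ has stable rank $\le e+1$.

From now on $K$ is a commutative Noetherian ring of finite Krull dimension $d$, and $\Gamma$ is a finitely generated
nilpotent group of class $l$. The ring $K\Gamma$ is left and right Noetherian~\cite[\S 1.5]{MR}.
Every infinite quotient of $\Gamma$ has a central element of infinite order. By J.~A.~Wolf~\cite{Wo}, there is
an integer $\delta\ge 0$ such that $\Gamma$ has $O(j^\delta)$ elements of word length $\le j$. We fix such a $\delta$.

We use the following theorem of J.~E.~Roseblade and P.~F.~Smith, and recall its proof.

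\begin{thm*}\cite{RS}
Every non-zero ideal of a quotient ring of $K\Gamma$ contains a non-zero central element.
\end{thm*}
\begin{proof}
Let $1=\Gamma_0\le\ldots\le\Gamma_r=\Gamma$ be a central series with cyclic factors. We show by induction on $i$ that if
$V\subsetneq U$ are ideals of $K\Gamma_i$ stable under conjugation by $\Gamma$, then $U/V$ has a non-zero
$\Gamma$-fixed element. This is clear for $i=0$. Let $\Gamma_i=\langle\Gamma_{i-1},g\rangle$, set
$P_n=\sum_{j=0}^nK\Gamma_{i-1}g^j$, and take the least $n$ with $U\cap P_n\not\subseteq V$. For this $n$ the sum is
direct. The constant terms of the elements of $U\cap P_n$ and $V\cap P_n$ form $\Gamma$-stable ideals $U_0$ and $V_0$
of $K\Gamma_{i-1}$. By the minimality of $n$, the $\Gamma$-equivariant map $(U\cap P_n)/(V\cap P_n)\to U_0/V_0$ is
bijective, and the inductive hypothesis applies.
\end{proof}

\begin{defn}
A \emph{simple $\Gamma$-algebra} over a field $F$ is a simple quotient algebra $S$ of $F\Gamma$ whose centre is $F$.
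\end{defn}

For a field extension $\Omega/F$ we write $M_\Omega=M\otimes_F\Omega$. If $S$ is a simple $\Gamma$-algebra over $F$,
then $S_\Omega$ is a simple $\Gamma$-algebra over $\Omega$. We need the following facts from Goldie's
theory~\cite[Ch.~2]{MR}. The ring $S$ has a simple Artinian two-sided ring of fractions. An element of $S$ with
zero right annihilator is regular, and a right ideal is essential if and only if it contains a regular element.
A module is \emph{torsion} if the annihilators of its elements are essential. If $r$ is regular, then $S/rS$ is torsion.

\begin{lem}\label{lem:prime}
Let $\Lambda$ be a prime quotient of $K\Gamma$, let $Z$ be its centre, and let $F$ be the fraction field of $Z$.
Then $S=\Lambda\otimes_ZF$ is a simple $\Gamma$-algebra over $F$ containing $\Lambda$. If $\Lambda$ is infinite, then
$Z$ contains an infinite Noetherian $K$-subalgebra $C$ of Krull dimension $\le d+1$.
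\end{lem}
\begin{proof}
Non-zero central elements of a prime ring are regular, so the first claim follows from the theorem above.
If the image of $K$ in $\Lambda$ is infinite, we take it as $C$. Otherwise this image is a finite field $k$, and the image
of $\Gamma$ is infinite. The latter contains a central element $\zeta$ of infinite order. Since $Z$ is a domain,
$\zeta$ is transcendental over $k$, and we take $C=k[\zeta]$.
\end{proof}

\begin{lem}\label{lem:simple}
Let $S$ be a simple $\Gamma$-algebra over $F$.
\begin{enumerate}
\item\label{item:fin} If $\dim_FS=D^2<\infty$, then for any $g\in\Gamma$ the image of $g^{D^l}$ in $S$ is central.
\item\label{item:inf} If $\dim_FS=\infty$, then there is $g\in S$ such that $w(g)$ is regular in $S_\Omega$
for any field extension $\Omega/F$ and any non-zero polynomial $w\in\Omega[t]$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $G$ be the image of $\Gamma$ in $S^\times$, and let $Z_1\le Z_2\le\ldots$ be its upper central series, so that
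$Z_1=G\cap F$. Any $g\in Z_2$ defines a character $\chi_g\colon G\to F^\times$ by $hgh^{-1}=\chi_g(h)g$, and
$g\mapsto\chi_g$ is a homomorphism with kernel $Z_1$.

In case~\eqref{item:fin}, taking reduced norms gives $\chi_g^D=1$, hence $Z_2/Z_1$ has exponent dividing $D$. The same then
holds for all $Z_{i+1}/Z_i$, $i\ge 2$, since this group embeds in $\Hom(G,Z_i/Z_{i-1})$.

In case~\eqref{item:inf}, the group $G/Z_1$ is infinite, so some $\chi_g$ has infinite order. Since $G$ is finitely
generated, there is $h\in G$ such that $q=\chi_g(h)$ is not a root of unity. We may assume that $\Omega$ is
algebraically closed and $w=t-\lambda$, where $\lambda\ne 0$. If $gs=\lambda s$ for some non-zero $s\in S_\Omega$, then
$h^{-i}s$ lies in the right ideal $\{s'\mid gs'=q^i\lambda s'\}$ for every $i\ge 0$. The sum of these right ideals is
direct, which is impossible in a Noetherian ring.
\end{proof}

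\begin{lem}\label{lem:growth}
Let $C$ be a commutative domain, let $B$ be a quotient of the ring $C\Gamma[t_1,\ldots,t_e]$, and let $Q$ be a finitely
generated $B$-module. Then any $\delta+e+1$ commuting endomorphisms of $Q$ satisfy a non-zero polynomial equation over $C$.
\end{lem}
\begin{proof}
Let $B_j$ be the $C$-span of the images of the elements $gt^\alpha$, where $g$ has length $\le j$ and $|\alpha|\le j$.
Let $q_1,\ldots,q_s$ generate $Q$. Choose $h$ so that the given endomorphisms map each $q_i$ into $\sum_k q_kB_h$.
Then a polynomial $p$ of degree $\le j$ in these endomorphisms maps each $q_i$ into $\sum_kq_kB_{hj}$.
Thus $p\mapsto(pq_1,\ldots,pq_s)$ is a linear map from a free $C$-module of rank $\binom{j+\delta+e+1}{j}$ to a
$C$-module with $O(j^{\delta+e})$ generators. For large $j$ it is not injective.
\end{proof}

\section{Some corollaries of Quillen's patching for centre-by-finite groups}

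The first three lemmas of this section adapt standard arguments of Bass, Suslin and Quillen to our setting.
The unit ideal is considered to have infinite height.

\begin{lem}\label{lem:height}
Let $A$ be a ring that is module-finite over a central Noetherian subring $R$, and let $0\le i<n$. Any
$\E_n(A)$-orbit of unimodular rows contains a row $u$ such that the ideal $\fa_i=R\cap(u_1A+\ldots+u_iA)$
has height $\ge i$.
\end{lem}
\begin{proof}
We use induction on $i$. Assume that $\fa_{i-1}$ has height $\ge i-1$, and let $\fp_1,\ldots,\fp_s$ be its minimal primes.
Choose $t_k\in R\setminus\fp_k$ lying in all $\fp_j$ with $j\ne k$, and choose $b\in\sum_{j\ne i}u_jA$ such that $(u_i,b)$ is
unimodular. Let $\kappa(\fp_k)$ be the residue field at $\fp_k$. The finite-dimensional algebra
$A_k=A\otimes_R\kappa(\fp_k)$ has stable rank $1$, so the elements $y\in A_k$ with
$u_i+by$ invertible form a non-empty Zariski open set. The image of $t_kA$ equals $A_k$ if $R/\fp_k$ is finite, and is
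Zariski dense in $A_k$ otherwise. Hence there is $y_k\in t_kA$ such that $u_i+by_k$ is invertible in $A_k$.
Replace $u_i$ by $u_i+b\sum y_k$. By Nakayama's lemma, $\fa_i$ is not contained in any $\fp_k$.
Since $\fa_i\supseteq\fa_{i-1}$, it has height $\ge i$.
\end{proof}

\begin{lem}\label{lem:extreme}
Let $T\cong\ZZ^r$, and let $\fa$ be an ideal of $KT$ of height $>d$. Then there are $f\in\fa$ and a homomorphism
$\chi\colon T\to\ZZ$, injective on the support of $f$, such that the terms of $f$ with the largest and the smallest
value of $\chi$ have coefficient $1$.
\end{lem}
\begin{proof}
For a commutative Noetherian ring $R$, the leading coefficients of the elements of an ideal of $R[x]$ form an ideal of
at least the same height~\cite[Ch.~III, \S 3]{Lam}. This also holds for ideals of $R[x^{\pm 1}]$, since their contractions
to $R[x]$ have the same height. Order $T$ lexicographically. Applying this fact $r$ times, we find $f_+\in\fa$ with highest
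coefficient $1$, and symmetrically $f_-\in\fa$ with lowest coefficient $1$. If $r=0$, take $f=1$. Otherwise take
$f=f_-+gf_+$, where $g\in T$ is so large that the support of $gf_+$ lies above that of $f_-$. Finally, choose $\chi$ that is
strictly increasing on the support of $f$.
\end{proof}

For commutative $A$, the next statement is due to R.~A.~Rao~\cite{Rao}. We follow the patching method of~\cite{Q,Su}.

\begin{lem}\label{lem:monic}
Let $A$ be a ring that is module-finite over a central subring $R$. Let $u(t)$ be a unimodular row of length $n\ge 3$
over $A[t]$ such that $u_n$ is monic. Then $u(t)\sim u(0)$ over $A[t]$.
\end{lem}
\begin{proof}
The $R$-module $A[t]/u_nA[t]$ is finitely generated, so $u_nA[t]$ contains a monic polynomial $f\in R[t]$.
Let $\fm$ be a maximal ideal of $R$. The ring $A_\fm[t]/(f)$ is finite over $R_\fm$, hence semilocal. Thus, after adding to $u_1$
a linear combination of the other entries over $A_\fm[t]$, it becomes invertible modulo $f$. Then the proper subrow $(u_1,u_n)$ is
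unimodular. Therefore $u(t)=\ee\,\varepsilon(t)$ for some $\varepsilon(t)\in\E_n(A_\fm[t])$.

Set $\alpha(y)=\varepsilon(t)^{-1}\varepsilon(t+y)$, so that $u(t+y)=u(t)\alpha(y)$. Since $\alpha(0)=1$, the matrix
$\alpha(y)$ is a product of $\E_n(A_\fm[t])$-conjugates of matrices $e_{ij}(yh)$. Let $x$ be a new variable. The conjugate
of $e_{ij}(x^{2k}h)$ by $e_{pq}(h')$ is a product of elementary matrices congruent to $1$ modulo $x^k$. For
$(p,q)\ne(j,i)$ this follows from the commutator relations, and for $(p,q)=(j,i)$ one first writes
$e_{ij}(x^{2k}h)=[e_{ir}(x^kh),e_{rj}(x^k)]$ with $r\ne i,j$. It follows that for some $k$ the matrix $\alpha(x^ky)$ is a
product of elementary matrices congruent to $1$ modulo $x$. Clearing denominators, we find $s_1\in R\setminus\fm$ and
$\beta\in\E_n(A[t,x,y])$ such that $\beta\equiv 1\bmod x$ and $\beta$ localizes to $\alpha(s_1^kx^ky)$. The row
$$
u(t+s_1^kx^ky)-u(t)\beta
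$$
is divisible by $x$ and annihilated by some $s_2\in R\setminus\fm$, so it vanishes at $x=s_2$. Hence $(s_1s_2)^k$ belongs to
$$
\fb=\{s\in R\mid u(t+sy)\sim u(t)\text{ over }A[t,y]\}.
$$
The substitutions $y\mapsto sy$ and $t\mapsto t+sy$, $s\in R$, show that $\fb$ is an ideal. Since $\fm$ was arbitrary,
$1\in\fb$. It remains to set $t=0$.
\end{proof}

The substitution $\psi$ in the next proof is a version of the Swan--Weibel homotopy trick. It was combined with monic
inversion for twisted reductive groups over Laurent polynomials in~\cite[\S\S 3--4]{St}.

\begin{lem}\label{lem:cbf}
Let $G$ be a finitely generated group whose centre has finite index, and let $n\ge\max(3,d+2)$. Then $u\sim\ee$ for any
unimodular row $u$ of length $n$ over $A=KG$.
\end{lem}
\begin{proof}
Let $T\cong\ZZ^r$ be a central subgroup of finite index, and set $R=KT$. By Lemma~\ref{lem:height} with $i=n-1>d$, we may
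assume that $u_1A+\ldots+u_{n-1}A$ contains an element $f\in R$ as in Lemma~\ref{lem:extreme}, with respect to some
$\chi\colon T\to\ZZ$. The transfer $g\mapsto g^{[G:T]}$ is a homomorphism $G\to T$, so after replacing $\chi$ by a positive
multiple we can extend it to $G$. Consider the homomorphism of $K$-algebras
$$
\psi\colon A\to A[t^{\pm 1}],\qquad g\mapsto gt^{\chi(g)}.
$$
Up to a power of $t$, the element $\psi(f)$ is a polynomial $f'\in R[t]$ whose leading coefficient and constant term
are invertible.

By Whitehead's lemma, $\diag(t^k,\ldots,t^k,t^{-(n-1)k})\in\E_n(A[t^{\pm 1}])$. Hence $\psi(u)\sim w$ over $A[t^{\pm 1}]$,
where $w_1,\ldots,w_{n-1}\in A[t]$. Since $f'\in\sum_{i<n}w_iA[t^{\pm 1}]$, we may add to $w_n$ any multiple of $f'$.
Using the constant term of $f'$, we achieve $w_n\in 1+tA[t]$. Using its leading coefficient, we then also make $w_n$ monic.
The right ideal $\sum w_iA[t]$ contains a power of $t$ and the element $w_n$, so $w$ is unimodular over $A[t]$
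by~\eqref{eq:prod}. By Lemma~\ref{lem:monic} we have $w\sim w(0)$, and $w(0)\sim\ee$ since $w_n(0)=1$.
Thus $\psi(u)\sim\ee$ over $A[t^{\pm 1}]$. Setting $t=1$, we obtain $u\sim\ee$.
\end{proof}

\section{Linear families of surjections}

Let $B$ be a ring, let $L$ and $M$ be $B$-modules, and assume that $M$ is finitely generated. A tuple
$Y=(Y_1,\ldots,Y_N)$ of homomorphisms $L\to M$ defines a homomorphism
$$
Y(v)=Y_1v_1+\ldots+Y_Nv_N\colon L[v]\to M[v]
$$
of modules over $B[v]=B[v_1,\ldots,v_N]$. We denote by $M[v]_j$ the homogeneous component of degree $j$.

\begin{defn}
The tuple $Y$ is \emph{nonsingular} if $Y(v)\bigl(L[v]_{j-1}\bigr)=M[v]_j$ for some $j\ge 1$.
\end{defn}

This equality then holds in all higher degrees, and it is preserved by extension of scalars. If $B$ is an algebra over a
field $F$, then a \emph{point} is a vector $\lambda\in\Omega^N$, where $\Omega/F$ is any field extension. It defines a
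homomorphism $Y(\lambda)\colon L_\Omega\to M_\Omega$. We write $\trdeg_F\lambda$ for the transcendence degree of $F(\lambda)/F$.

\begin{lem}\label{lem:bertini}
Let $B$ be an algebra over a field $F$.
\begin{enumerate}
\item\label{item:crit} A tuple $Y$ is nonsingular if and only if $Y(\lambda)$ is surjective for every point $\lambda\ne 0$.
\item\label{item:bert} Let $F$ be infinite, and let $Y$ have length $N+s$, $s\ge 0$. Assume that $Y(\lambda)$ is surjective whenever
$\trdeg_F\lambda>s$. Then some $N$ linear combinations of the $Y_i$ over $F$ form a nonsingular tuple.
\end{enumerate}
\end{lem}
\begin{proof}
Let $Q$ be the cokernel of $Y(v)$, and let $\fa$ be its annihilator in $F[v]$. The ideal $\fa$ is homogeneous. The cokernel of
$Y(\lambda)$ is $Q\otimes_{F[v]}\Omega$, so $Y(\lambda)$ is surjective at all points outside the zero set $V(\fa)$.
On the other hand, let $\fq$ be a minimal prime of $\fa$. Since $Q$ is finitely generated over $B[v]$, we have $Q_\fq\ne 0$.
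This module is annihilated by a power of $\fq$, so $Q_\fq\ne\fq Q_\fq$. Thus $Y(\lambda)$ is not surjective at the generic
points of $V(\fa)$.

Since $Q$ is generated in degree $0$, the tuple $Y$ is nonsingular if and only if $V(\fa)\subseteq\{0\}$. This
gives~\eqref{item:crit}. In~\eqref{item:bert}, the cone $V(\fa)\subseteq\Aff^{N+s}_F$ has dimension $\le s$. Since $F$ is
infinite, some linear subspace of dimension $N$ defined over $F$ meets it at most in $0$, and we apply~\eqref{item:crit}.
\end{proof}

The use of nonsingular tuples is that they can be added to an arbitrary homomorphism.

\begin{lem}\label{lem:robust}
Let $Y$ be a nonsingular tuple, and let $X\colon L\to M$ be any homomorphism.
\begin{enumerate}
\item\label{item:fg} The cokernel of $X+Y(v)\colon L[v]\to M[v]$ is finitely generated over $B$.
\item\label{item:gen} If $B$ is a quotient of $F\Gamma$ for a field $F$, then $X+Y(\lambda)$ is surjective whenever
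$\trdeg_F\lambda>\delta$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $j$ be as in the definition. Modulo the image of $X+Y(v)$, any element of $M[v]_k$ with $k\ge j$ is congruent to an element
of $M[v]_{k-1}$. This proves~\eqref{item:fg}. In~\eqref{item:gen}, choose $\delta+1$ algebraically independent coordinates of
$\lambda$. By Lemma~\ref{lem:growth} the cokernel is annihilated by a non-zero polynomial in the corresponding variables,
and this polynomial does not vanish at $\lambda$.
\end{proof}

We now construct nonsingular tuples over simple $\Gamma$-algebras. As in Stafford's work~\cite{Sf77,Sf78}, the starting point is
that a non-zero right ideal of a simple ring annihilates no non-zero module. For $N=1$ the next lemma says that finitely generated
torsion modules are cyclic. The corresponding statement for Weyl algebras was proved by a different method in~\cite{AMP}.

\begin{lem}\label{lem:torsion}
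Let $S$ be a simple $\Gamma$-algebra over an infinite field $F$. Let $M$ be a finitely generated torsion $S$-module, and let
$L\ne 0$ be a right ideal of $S$. For any $N\ge 1$ there are $y_1,\ldots,y_N\in M$ such that the maps $L\to M$, $r\mapsto y_ir$,
form a nonsingular tuple.
\end{lem}
\begin{proof}
By Noetherian induction we may assume that $M\ne 0$, and that the claim holds for all proper quotients of $M$, for all $L$ and $N$.
Set $s=N+\delta$. Choose a uniform submodule $U\ne 0$ of $M$, that is, one in which any two non-zero submodules have non-zero
intersection. Set $L_1=L$. Given a right ideal $L_i\ne 0$, we have $UL_i=USL_i=U$, so there is $y_i\in U$ with $y_iL_i\ne 0$.
Since $M$ is torsion, $L_{i+1}=L_i\cap\Ann(y_i)$ is non-zero. In this way we obtain $y_1,\ldots,y_s$ and $L_{s+1}\ne 0$. Set
$$
M'=y_1L_1\cap\ldots\cap y_sL_s\ne 0.
$$
If $\lambda\in\Omega^s$ is a non-zero point and $\lambda_i$ is its last non-zero coordinate, then $y(\lambda)=\sum y_k\lambda_k$
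acts on $L_i$ as $y_i\lambda_i$. Hence
\begin{equation}\label{eq:cover}
y(\lambda)L_\Omega\supseteq M'_\Omega\qquad\text{for all points }\lambda\ne 0.
\end{equation}
By the inductive hypothesis, there are $y_1',\ldots,y_N'\in M$ inducing a nonsingular tuple $L_{s+1}\to M/M'$.

By Lemma~\ref{lem:bertini}\eqref{item:bert}, it is enough to show that $y(\lambda)+y'(\mu)\colon L_\Omega\to M_\Omega$ is surjective
whenever $\trdeg_F(\lambda,\mu)>s$. For such a point we have $\mu\ne 0$ and $\trdeg_{F'}\lambda>\delta$, where $F'=F(\mu)$. Set
$$
\overline M=M_{F'}\big/y'(\mu)(L_{s+1})_{F'}.
$$
Since $\mu\ne 0$, the submodule $M'_{F'}$ maps onto $\overline M$. By~\eqref{eq:cover}, the elements $y_1,\ldots,y_s$ induce a
nonsingular tuple $L_{F'}\to\overline M$. By Lemma~\ref{lem:robust}\eqref{item:gen}, applied over $F'$, the map
$y(\lambda)+y'(\mu)\colon L_\Omega\to\overline M_\Omega$ is surjective. Finally, $y(\lambda)$ vanishes on $L_{s+1}$, so the image of
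$y(\lambda)+y'(\mu)$ in $M_\Omega$ contains the kernel of $M_\Omega\to\overline M_\Omega$.
\end{proof}

Below a row of length $m$ is identified with the homomorphism that it defines on columns of length $m$.

\begin{lem}\label{lem:family}
Let $S$ be a simple $\Gamma$-algebra over an infinite field $F$, and assume that $\dim_FS\ge N^2$. Let $a$ be a row of length $m\ge 2$
over $S$, let $c\in S$, and let $L$ be the module of columns $r\in S^m$ such that $ar\in cS$. Then there are rows $x_1,\ldots,x_N$ of
length $m$ over $S$ such that the maps $cx_i\colon L\to cS$ form a nonsingular tuple.
\end{lem}
\begin{proof}
We may assume that $c\ne 0$. We may also assume that $m=2$, by taking the other entries of the $x_i$ to be zero.

Let $\dim_FS=D^2<\infty$. Over $\bar F$ we have $S_{\bar F}=\End(W)$ with $\dim W=D$. Then $cS_{\bar F}=\Hom(W,cW)$ and
$L_{\bar F}=\Hom(W,W')$, where $W'=a^{-1}(cW)\subseteq W^2$ has dimension $\ge D+\dim cW$. The linear map $x\mapsto cx|_{W'}$ from the
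space of all rows to $\Hom(W',cW)$ is onto, and the non-surjective elements of $\Hom(W',cW)$ form a subvariety of codimension
$\dim W'-\dim cW+1>D\ge N$. So Lemma~\ref{lem:bertini}\eqref{item:bert} applies to the maps $cx$, where $x$ runs over a basis of
the space of rows.

Now let $\dim_FS=\infty$. It is enough to find rows $x_i$ that form a nonsingular tuple $L\to S$. We do this in three steps.

\emph{Step 1. There are rows $\pi_1,\pi_2$ over $S$, a regular element $r\in S$, and a right ideal $L'\ne 0$, such that}
\begin{equation}\label{eq:split}
(\pi_1,\pi_2)(L)\supseteq rS\oplus L'.
\end{equation}
Let $\mathcal Q$ be the ring of fractions of $S$, and let $k$ be its length as a module over itself. Since $S^2/L$ embeds in $S/cS$ and
$c\ne 0$, the submodule $L\mathcal Q$ of $\mathcal Q^2$ has length $>k$. Hence $\mathcal Q^2$ has a basis $b_1,b_2$ with $b_1\in L$, and
$L\cap b_2\mathcal Q\ne 0$. Multiplying the dual basis on the left by a suitable regular $r\in S$, we obtain rows $\pi_1,\pi_2$ over $S$.
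Then~\eqref{eq:split} holds with $L'=\pi_2(L\cap b_2\mathcal Q)$.

Take $g$ as in Lemma~\ref{lem:simple}\eqref{item:inf}. For a point $\mu\in\Omega^N$, set
$$
w_\mu=\mu_1+\mu_2g+\ldots+\mu_Ng^{N-1},\qquad M_\mu=S_{F(\mu)}\big/w_\mu rS_{F(\mu)}.
$$
If $\mu\ne 0$, then $M_\mu$ is torsion.

\emph{Step 2. There is a finite-dimensional $F$-subspace $V\subseteq S$ such that for every point $\mu\ne 0$ some $N+\delta$ elements
of $V_{F(\mu)}$ induce a nonsingular tuple $L'_{F(\mu)}\to M_\mu$.}

Let $\Spec R$ be an integral closed subscheme of $\Aff^N_F$ other than the origin, and let $\mu$ be its generic point.
Lemma~\ref{lem:torsion} provides $\eta_1,\ldots,\eta_{N+\delta}\in S_{F(\mu)}$ inducing a nonsingular tuple. This means that all monomials in
$v$ of some degree $j$ belong to
$$
w_\mu r\,S_{F(\mu)}[v]_j+\eta(v)L'_{F(\mu)}[v]_{j-1}.
$$
These are finitely many identities. Hence there is $f\in R\setminus 0$ such that the $\eta_i$ and these identities are defined over $R_f$, and they
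specialize to every point of $\Spec R_f$. Moreover, the $\eta_i$ lie in $V'\otimes_FR_f$ for a finite-dimensional subspace $V'\subseteq S$.
By Noetherian induction, finitely many subschemes of the form $\Spec R_f$ cover $\Aff^N_F\setminus 0$. We let $V$ be the sum of the corresponding $V'$.

\emph{Step 3.} Let $y_1,\ldots,y_s$ be a basis of $V$. By Lemma~\ref{lem:bertini}\eqref{item:bert}, it remains to show that
$$
w_\mu\pi_1+y(\lambda)\pi_2\colon L_\Omega\to S_\Omega
$$
is surjective for every $(\mu,\lambda)\in\Omega^{N+s}$ with $\trdeg_F(\mu,\lambda)>s$. By~\eqref{eq:split}, it is enough to show that
$y(\lambda)$ maps $L'_\Omega$ onto $M_\mu\otimes_{F'}\Omega$, where $F'=F(\mu)$. We have $\mu\ne 0$ and $\trdeg_{F'}\lambda>s-N$, and we may assume that
$M_\mu\ne 0$. Then the elements $\eta_1,\ldots,\eta_{N+\delta}\in V_{F'}$ given by Step~2 are linearly independent. Complete them to a basis of
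$V_{F'}$ by a tuple $\eta'$, and write $y(\lambda)=\eta(\lambda')+\eta'(\lambda'')$. The vector $\lambda''$ has $s-N-\delta$ coordinates, so
$\trdeg_{F'(\lambda'')}\lambda'>\delta$. We conclude by Lemma~\ref{lem:robust}\eqref{item:gen}, applied over $F'(\lambda'')$ with $X=\eta'(\lambda'')$.
\end{proof}

The last lemma of this section allows us to choose the parameters in a ring. It is an elementary relative of the sieve of
T.~Ekedahl~\cite{Ek} and of the avoidance theorem of O.~Gabber, Q.~Liu and D.~Lorenzini~\cite[\S 2]{GLL}.

Let $C$ be a commutative ring, and let $Q$ be a module over $C[v_0,\ldots,v_N]$. For $\lambda\in C^{N+1}$, set
$Q(\lambda)=Q/\sum_i Q(v_i-\lambda_i)$. We say that $\lambda$ is \emph{admissible} for an ideal $\fc$ of $C$ if
$Q(\lambda)=\fc Q(\lambda)$. A maximal ideal of $C$ is \emph{exceptional} for $Q$ if no $\lambda$ is admissible for it.

\begin{lem}\label{lem:sieve}
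Let $C$ be Noetherian of Krull dimension $\le e$, and let $\Sigma_0,\ldots,\Sigma_e$ be disjoint sets of variables $v_i$. Assume that for every
prime $\fp$ of $C$ and every $i$, the module $Q/\fp Q$ is annihilated by a non-zero polynomial in $(C/\fp)[\Sigma_i]$.
\begin{enumerate}
\item\label{item:exc} There are only finitely many exceptional ideals, and their residue fields are finite.
\item\label{item:sieve} If there are no exceptional ideals, then $Q(\lambda)=0$ for some $\lambda\in C^{N+1}$.
\end{enumerate}
\end{lem}
\begin{proof}
Admissibility for $\fc$ depends only on the class of $\lambda$ modulo $\fc$. It passes to larger ideals and to products of ideals, so it is
equivalent to admissibility for all minimal primes of $\fc$. We first prove the following claim.

\smallskip
\noindent$(*)$ \emph{Let $\fp$ be a prime such that $C/\fp$ is infinite. There is $s_0\in C\setminus\fp$ such that for any $s\in s_0C\setminus\fp$ and
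any $\mu\in C^{N+1}$, there is $\lambda\equiv\mu\bmod s$ for which $Q(\lambda)/\fp Q(\lambda)$ is annihilated by a power of $s$.}
\smallskip

We may assume that $\fp=0$. Let $p_i\in C[\Sigma_i]$ be non-zero polynomials annihilating $Q$. Choose a finite set $\Theta\subseteq C$ with
$|\Theta|>\deg p_i$ for all $i$. Let $s_0$ be the product of one non-zero coefficient of each $p_i$ and of all differences of distinct elements of
$\Theta$. We choose the coordinates of $\lambda$ in $\Sigma_0,\ldots,\Sigma_e$ successively, so that $p_i(\lambda)$ lies in no minimal prime of
the ideal $(p_0(\lambda),\ldots,p_{i-1}(\lambda))$ of $C_s$. The remaining coordinates are those of $\mu$.

To see that this is possible, let $\fq_1,\ldots,\fq_h$ be the contractions of these minimal primes to $C$. Choose $t_k\notin\fq_k$ lying in all
$\fq_j$ with $j\ne k$. Modulo $\fq_k$ the polynomial $p_i$ is non-zero and the elements of $st_k\Theta$ are distinct. Hence there is a vector $\theta_k$
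with entries in $\Theta$, indexed by $\Sigma_i$, such that $p_i(\mu+st_k\theta_k)\notin\fq_k$. We set $\lambda=\mu+s\sum_kt_k\theta_k$ on $\Sigma_i$.

By construction, any prime of $C_s$ containing $p_0(\lambda),\ldots,p_i(\lambda)$ has height $>i$. Therefore $p_0(\lambda),\ldots,p_e(\lambda)$
generate the unit ideal of $C_s$. Since they annihilate $Q(\lambda)$, this proves~$(*)$.

Let $\fp$ be a generic point of the closure of the set of exceptional ideals in $\Spec C$. If $C/\fp$ were infinite, then by $(*)$ all exceptional
ideals containing $\fp$ would contain $s_0$, and would not be dense in $V(\fp)$. So $C/\fp$ is a finite field, which proves~\eqref{item:exc}.

If~\eqref{item:sieve} fails, let $\fc$ be maximal among the ideals for which no vector is admissible. By the Chinese remainder theorem, some minimal prime
$\fp$ of $\fc$ is not a maximal ideal. Then $C/\fp$ is infinite. Choose $s\in s_0C\setminus\fp$ lying in all other minimal primes of $\fc$. By the choice of
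$\fc$, some $\mu$ is admissible for $\fc+sC$. Take $\lambda$ as in $(*)$. It is admissible for $\fc+sC$, and hence for the other minimal primes and for
$\fp+sC$. Thus multiplication by $s$ on $Q(\lambda)/\fp Q(\lambda)$ is both surjective and nilpotent, and $\lambda$ is admissible for $\fp$ as well.
Then it is admissible for $\fc$, a contradiction.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set
$$
N=(d+2)(\delta+3),\qquad k=(N!)^l,\qquad \Delta=[\Gamma,\Gamma^k],
$$
where $\Gamma^k$ is the subgroup generated by all $k$-th powers. This subgroup has finite index in $\Gamma$, and its image in $\Gamma/\Delta$ is central.

Let $(a,c)$ be a unimodular row over $A$, where $a=(a_1,\ldots,a_m)$ and $m\ge 2$. We say that a row $x$ of length $m$ is a \emph{solution modulo $J$} if
$a+cx$ is unimodular modulo $J$. We prove the following for all ideals $J$ of $A$.

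\smallskip
\noindent$(P_J)$ \emph{For any ideal $H\subseteq I$, any solution modulo $J+H$ is congruent modulo $H$ to a solution modulo $J$.}
\smallskip

\noindent Statement~\eqref{item:red} is the case $J=0$, $H=I$, applied to the solution $x=0$. By Noetherian induction, we may assume that $J\ne A$ and that
$(P_{J'})$ holds for all $J'\supsetneq J$. Let $x$ be a solution modulo $J+H$.

Assume first that $J$ is not prime, so that $J_1J_2\subseteq J$ for some ideals $J_1,J_2\supsetneq J$. By $(P_{J_1})$ there is a solution $x'$ modulo $J_1$ with
$x'\equiv x\bmod H$. By~\eqref{eq:prod} it is a solution modulo $(J+H)J_1$, and hence modulo $J_2+HJ_1$. By $(P_{J_2})$, applied to the ideal $HJ_1$,
there is a solution $x''$ modulo $J_2$ with $x''\equiv x'\bmod HJ_1$. It is still a solution modulo $J_1$, so by~\eqref{eq:prod} it is a solution modulo $J$.

Now let $J$ be prime. Set $\Lambda=A/J$, and let $Z$, $F$, $S$ be as in Lemma~\ref{lem:prime}. We work in $\Lambda$. After replacing $a$ by $a+cx$,
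we assume that $a$ is unimodular modulo the image $\bar H$ of $H$. We may assume that $\bar H\ne 0$. If $\Lambda$ is finite, then it is a simple Artinian ring, so
$\bar H=\Lambda$, and we conclude since $\sr(\Lambda)=1$. So let $\Lambda$ be infinite, and let $C\subseteq Z$ be as in Lemma~\ref{lem:prime}. In particular, $F$ is
infinite. Since $I\not\subseteq J$, the image of $\Gamma^k$ in $S$ is not central. Hence $\dim_FS>N^2$ by Lemma~\ref{lem:simple}\eqref{item:fin}.

Let $L$ be the module of columns $r\in\Lambda^m$ with $ar\in c\Lambda$. It does not change when $a$ is replaced by $a+cx$. By Lemma~\ref{lem:family}, there are rows
$x_1,\ldots,x_N$ such that the maps $cx_i\colon L\otimes_ZF\to cS$ form a nonsingular tuple. Clearing denominators, we take them over $\Lambda$. Nonsingularity
amounts to finitely many identities, one for each element $cv^\alpha$ of a fixed degree. Hence there is a non-zero $z\in Z$ such that
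\begin{equation}\label{eq:nonsing}
\text{the maps } cx_i\colon L_z\to c\Lambda_z,\ 1\le i\le N,\text{ form a nonsingular tuple over }\Lambda_z.
\end{equation}
By the theorem of Roseblade and Smith, we can multiply $z$ by a non-zero central element of $\bar H$, and assume that $z\in\bar H$. Then we replace each $x_i$ by
$zx_i$. This preserves~\eqref{eq:nonsing}, and now all $x_i$ have entries in $z\Lambda$.

Applying the inductive hypothesis to the preimage of $z\Lambda$ in $A$, we may assume that $a$ is unimodular modulo $z\Lambda$. It is now enough to find a row $x$ with
entries in $z\Lambda$ such that $a+cx$ is unimodular over $\Lambda_z$. Indeed, the right ideal of $\Lambda$ generated by its entries then contains a power of $z$, and so
equals $\Lambda$ by~\eqref{eq:prod}.

For any row $x_0$ with entries in $z\Lambda$, let $Q_{x_0}$ be the quotient of $\Lambda_z[v_0,\ldots,v_N]$ by the right ideal generated by the entries of
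$$
a+c(x_0v_0+x_1v_1+\ldots+x_Nv_N).
$$
Set $B=\Lambda_z[v_0]$. Since $(a,c)$ is unimodular, $Q_{x_0}$ is generated by the class of $c$. The row $X=a+cx_0v_0$ maps $L_z[v_0]$ to $cB$, and thus $Q_{x_0}$ is a
quotient of the cokernel of
$$
X+\sum_{i=1}^Ncx_iv_i\colon L_z[v_0][v_1,\ldots,v_N]\to cB[v_1,\ldots,v_N].
$$
By~\eqref{eq:nonsing} and Lemma~\ref{lem:robust}\eqref{item:fg}, the module $Q_{x_0}$ is finitely generated over $B$. For any prime $\fp$ of $C$, the ring $B/\fp B$ is a
quotient of $(C/\fp)\Gamma[t_1,t_2]$, via $t_1\mapsto z^{-1}$ and $t_2\mapsto v_0$. Divide $v_1,\ldots,v_N$ into $d+2$ sets of $\delta+3$ variables each. By
Lemma~\ref{lem:growth}, the module $Q_{x_0}$ satisfies the assumptions of Lemma~\ref{lem:sieve} with $e=d+1$, whatever $x_0$ is.

We apply that lemma twice. First take $x_0=0$. By Lemma~\ref{lem:sieve}\eqref{item:exc}, there are finitely many exceptional ideals for $Q_0$, and they are non-zero since
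$C$ is infinite. Let $\fb\ne 0$ be their product. The ideal $z\Lambda$ is the image of an ideal of $A$ contained in $I$. Hence, by the inductive hypothesis applied to the preimage
of $\fb\Lambda$, there is a row $x_0$ with entries in $z\Lambda$ such that $a+cx_0$ is unimodular modulo $\fb\Lambda$.

For this $x_0$, the module $Q_{x_0}$ has no exceptional ideals. Indeed, let $\fm$ be a maximal ideal of $C$. If $\fm$ is exceptional for $Q_0$, then $(1,0,\ldots,0)$ is
admissible for $\fm$. Otherwise, take a vector admissible for $\fm$ with respect to $Q_0$, and replace its coordinate $\lambda_0$ by $0$. By
Lemma~\ref{lem:sieve}\eqref{item:sieve}, there is $\lambda\in C^{N+1}$ with $Q_{x_0}(\lambda)=0$. Then $x=\sum_{i=0}^Nx_i\lambda_i$ has entries in $z\Lambda$, and $a+cx$ is unimodular
over $\Lambda_z$. This proves $(P_J)$, and hence statement~\eqref{item:red}.

To prove statement~\eqref{item:trans}, let $u$ be a unimodular row of length $n\ge\max(3,d+2)$ over $A$. By Lemma~\ref{lem:cbf}, we have $u\sim\ee$ over $A/I=K[\Gamma/\Delta]$.
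Elementary matrices lift to $A$, so we may assume that $u\equiv\ee\bmod I$. By~\eqref{item:red} with $m=n-1$ and $c=u_n$, further elementary transformations make the subrow
$(u_1,\ldots,u_{n-1})$ unimodular. Hence $u\sim\ee$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:free}]
Set $A=K\Gamma$. Any unimodular row over $A$ is unimodular over the group ring of a finitely generated subgroup. Since $d\le 1$, Theorem~\ref{thm:main} shows that $u\sim\ee$ for all
unimodular rows $u$ of length $n\ge 3$ over $A$. If $P\oplus A\cong A^n$ with $n\ge 3$, then $P$ is the kernel of such a row, and hence is free. The first claim follows by cancelling
free summands one at a time.

Any finitely generated projective $A$-module is induced from a finitely generated subgroup $\Gamma'$. If $\Gamma$ is torsion-free, then $K\Gamma'$ is an iterated skew Laurent extension
of $K$, so its finitely generated projective modules are stably free by the twisted Grothendieck theorem~\cite{FH}, \cite[Ch.~12]{MR}. This gives the second claim.
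\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sr}]
Let $T\cong\ZZ^r$ be a central subgroup of finite index in $\Gamma/\Delta$. The image of the transfer $\Gamma/\Delta\to T$ has finite index, so $r\le b$. Since $A/I$ is finite over $KT$,
we have $\sr(A/I)\le d+b+1$. Let $(a,c)$ be a unimodular row over $A$, where $a$ has length $\max(2,d+b+1)$. Replacing $a$ by a suitable $a+cx$, we make it unimodular modulo $I$, and then
Theorem~\ref{thm:main}\eqref{item:red} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:top}]
The group $\Gamma$ is the fundamental group of a closed aspherical $3$-manifold. Let $X$ be one of the given complexes, and consider the exact sequence
$$
0\to\pi_2(X)\to C_2(\widetilde X)\to C_1(\widetilde X)\to C_0(\widetilde X)\to\ZZ\to 0.
$$
Since $\Gamma$ has cohomological dimension $3$ and Euler characteristic $0$, the $\ZZ\Gamma$-module $\pi_2(X)$ is finitely generated projective of rank $\chi$. By
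Corollary~\ref{cor:free} it is free. Since $H^3(\Gamma,\ZZ\Gamma)\cong\ZZ$, a basis of $\pi_2(X)$ identifies $H^3(\Gamma,\pi_2(X))$ with $\ZZ^\chi$. The $k$-invariant of $X$ is the class of the
identity map of $\pi_2(X)$ in this group. Every class in $H^3(\Gamma,\ZZ\Gamma)$ is its image under a homomorphism $\pi_2(X)\to\ZZ\Gamma$, so the $k$-invariant is a primitive vector.
The group $\GL_\chi(\ZZ)$ acts transitively on primitive vectors. Thus the triple formed by $\pi_1(X)$, $\pi_2(X)$ and the $k$-invariant depends only on $\Gamma$ and $\chi$, up to
isomorphism. By the theorem of S.~Mac~Lane and J.~H.~C.~Whitehead~\cite{MW}, this triple determines the homotopy type of a $2$-complex.
\end{proof}

\end{document}
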